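# Lifting affine manifolds to non-archimedean analytic spaces in any dimension and characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kontsevich and Soibelman proved, for a field $K$ of residue characteristic zero, that a compact $K$-affine surface with focus-focus singularities is the base of a torus fibration on a compact $K$-analytic surface. We extend this theorem to every complete non-archimedean field and to manifolds of any dimension with simple unimodular singularities. No rationality or polarization is assumed, the given $K$-affine structure is attained exactly, and the lifting with standard local models is unique. For surfaces in residue characteristic zero we also allow arbitrary isolated singular points: a Stein lifting exists if and only if one exists near each of them.

## 1. Introduction

### 1.1

Let $X$ be an analytic space over a complete non-archimedean field $K$. Suppose that a map $\pi:X\to B$ looks like $\log|\cdot|:(\mathbb G_m^{an})^n\to\mathbb R^n$ locally over an open set $B^{sm}$. Then $B^{sm}$ has an integral affine structure. In residue characteristic zero a volume form refines it to a *$K$-affine structure*, whose transition maps lie in $GL(n,\mathbb Z)\ltimes(K^\times)^n$.

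The Lifting Problem of [KoSo, §7.3] asks to construct $X$ from this structure. Theorem 5 of that paper solves it for compact oriented surfaces with focus-focus singularities. Its authors note that their gluing formulas make sense in any characteristic (§11.7). They expect a version in higher dimension (§11.8), and they ask which singularities can be allowed (§7.3).

The closest later result is due to Gross and Siebert [GS3]. They construct formal degenerations in any dimension from an integral polyhedral decomposition and a polarization. They work in characteristic zero; see [GS3, Theorem 5.2] for rings of definition and [RS] for periods. Smoothings without polarization, in characteristic zero, are constructed in [CLM] and [FFR]. The passage from varieties to affine structures is studied in [NXY], [Ya] and [KL]. In [Gr] and [CS] analytic spaces are built from Lagrangian fibrations by Floer theory.

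### 1.2

We improve Theorem 5 of [KoSo] in two directions.

Theorem 1 solves the Lifting Problem **in every dimension and over every $K$**, including $\mathbb Q_p$ and $\mathbb F_p((t))$. The singularities are those coming from products of the varieties
$$x_0\cdots x_k=1+w_1+\dots+w_l .$$
In dimension three they comprise the edges and both kinds of trivalent vertices. The theorem includes a definition of the induced $K$-affine structure which uses no logarithms. It also shows that this structure determines the fibration, among those with the same local models, up to a unique isomorphism.

Theorem 2 concerns surfaces with finitely many **arbitrary singular points**, in residue characteristic zero. It says that local Stein solutions of the Lifting Problem always extend, as germs, to a global one. The hypothesis is evidently necessary.

### 1.3

The method can be seen on a circle. If a Laurent series without constant term is restricted from an annulus to a smaller one, its norm drops by a fixed factor. As in the Cartan–Serre finiteness argument, this forces the sheaf $\mathcal O/K$ to have no cohomology on a compact base. By duality there is then exactly one way to take the "constant term" of a function, and likewise of a unit. This gives the $K$-affine structure.

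The same estimate for vector fields shows that $X$ and its $K$-affine structure have the same deformations and the same obstructions. This use of a period map is modelled on the Serre–Tate theory of Brantner and Taelman [BT]. The cohomological statement is an analytic counterpart of computations in [GS2]. The local equations are those of Gross and Siebert, and their projections to the base are versions of the maps in [KoSo, §8] and [Ya].

### 1.4

Part I is local. Parts II and III contain the statements and proofs of Theorems 1 and 2. Section 8 says what remains open. We use the standard theory of analytic spaces [Be], of sheaves on manifolds [KaS] and of gerbes with abelian band [Gi].

# Part I

## 2. Simple singularities

### 2.1 Definitions

The absolute value of $K$ is assumed non-trivial. For a proper map $\pi:X\to B$ put $\mathcal O=\pi_*\mathcal O_X$ and $|g|_b=\sup_{\pi^{-1}(b)}|g|$. If a sheaf $\mathcal F$ has such pointwise norms, put
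$$\mathcal F_r=\{g:\ |g|_b<e^{-r}\text{ for all }b\},\qquad \mathcal F_{r,s}=\mathcal F_r/\mathcal F_s\quad(r<s).$$
As sheaves, $\mathcal F_r=\bigcup_{s>r}\mathcal F_s$. Groups are identified with constant sheaves, so this defines $K_r$ and $K_{r,s}$. The map $\pi$ is *Stein* if $B$ has a basis of open sets with Stein preimages.

Let $\Lambda$ be the sheaf of integral covectors on an integral affine manifold. A *$K$-affine structure* is an extension
$$1\to K^\times\to \mathit{Aff}\to\Lambda\to0$$
with a compatible homomorphism $\log|\cdot|$ to the sheaf of affine functions with integral slopes. Put $\overline{\mathit{Aff}}=\mathit{Aff}/(1+K_0)$. Isomorphisms of such sheaves must respect constants and $\log|\cdot|$. We extend them over singular points by direct image.

A point is *$\pi$-smooth* if near it $\pi=\log|z|$ in some *toric coordinates* $z$. Put $\omega_z=\bigwedge dz_i/z_i$. For positively oriented $z$, let $\operatorname{Res}(\varphi\,\omega_z)$ be the constant term of $\varphi$.

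Two positively oriented systems differ by a monomial substitution followed by $z_i'=z_i(1+\phi_i)$ with $\phi_i\in\mathcal O_0$. Hence $\omega_{z'}/\omega_z\in1+\mathcal O_0$. The residue is independent of the system in every characteristic. Indeed, the equations $\operatorname{Res}_z(z'^m\omega_{z'})=\delta_{m,0}$ are identities between integral power series in the coefficients of the $\phi_i$. They hold over $\mathbb Q$, where $z'^m\omega_{z'}-\delta_{m,0}\omega_z$ is exact.

### 2.2 Models

Let $M$ be an $n$-dimensional product of a split torus and finitely many *blocks*
$$\{x_0\cdots x_k=1+w_1+\dots+w_l\}\subset\mathbb A^{k+1}\times\mathbb G_m^l,\qquad k,l\ge1 .$$
It is smooth. Denote by $w$ the list of all $N$ invertible coordinates, and write the equation of the block $\beta$ as
$$F_\beta:=\prod_{i\in A_\beta}x_i-f_\beta=0,\qquad f_\beta=\sum_{j\in E_\beta}w_j .$$
One index $j\in E_\beta$ stands for the constant term, and for it $w_j=1$, $u_j=0$. For $u\in\mathbb R^N$ put $h_\beta(u)=\max_{j\in E_\beta}u_j$, and let
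$$P=\Big\{(\xi,u):\ \sum_{i\in A_\beta}\xi_i=h_\beta(u)\text{ for all }\beta\Big\}.$$

Choose arbitrary continuous functions $c_i(u)$. For $b=(\xi,u)\in P$, let $I_\beta(b)\subset A_\beta$ be the set where $\xi_i-c_i(u)$ is minimal, and $J_\beta(b)\subset E_\beta$ the set where $u_j$ is maximal. Define closed sets
$$Z_\beta=\{|J_\beta|\ge2\},\quad D_i=Z_\beta\cap\{i\in I_\beta\}\ \ (i\in A_\beta),\quad \Delta=\bigcup_\beta Z_\beta\cap\{|I_\beta|\ge2\}.$$
The functions $u$, together with the differences of the $\xi_i-c_i(u)$ within each block, identify $P$ with $\mathbb R^n$. In these *conical coordinates* the above sets are polyhedral, and $\Delta$ has codimension two.

A point of $M^{an}$ with $u=\log|w|$ satisfies $\sum_{A_\beta}\log|x_i|\le h_\beta(u)$. So for some $t_\beta\in\mathbb R$ the numbers $\xi_i=\max(\log|x_i|,\,c_i(u)+t_\beta)$ have sum $h_\beta(u)$. They do not depend on the choice of $t_\beta$. We obtain a map $\pi:M^{an}\to P$, called a *model*, with fibres
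$$\pi^{-1}(b)=\{\,|w|=e^u,\ \ |x_i|\le e^{\xi_i}\text{ with equality unless }b\in D_i\,\}.\tag{1}$$
It is locally bounded and has closed graph, hence is continuous. By (1) it is proper.

For a multi-index $\mathbf i=(i_\beta)\in\prod A_\beta$, let $M_{\mathbf i}\subset M$ be the open torus with coordinates $w$ and $x_i$, $i\notin\mathbf i$. These are toric coordinates at any $b\notin\Delta$ such that $i_\beta\in I_\beta(b)$ for all $\beta$.

Let $\mathit{Aff}_P$ be the sheaf generated by $K^\times$ and the $w_j$ on $P$, and by $x_i$ on $P\setminus D_i$, with the relations $\prod_{A_\beta}x_i=w_j$ on $\{J_\beta=\{j\}\}$. It is a $K$-affine structure on $P\setminus\Delta$, and it maps to $\mathcal O^\times/(1+\mathcal O_0)$.

Call $b$ a *vertex* if $I_\beta(b)=A_\beta$ and $J_\beta(b)=E_\beta$ for all $\beta$. *Every germ of a model is a germ at a vertex of another model.* Indeed, a block with $|I_\beta|=1$ or $|J_\beta|=1$ can be replaced by a torus. In any other block choose $i_0\in I_\beta$ and distinct $j_0,j_1\in J_\beta$, and substitute
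$$x'_{i_0}=\frac{x_{i_0}}{w_{j_0}}\prod_{i\in A_\beta\setminus I_\beta}x_i,\qquad w'_{j_1}=\frac1{w_{j_0}}\Big(w_{j_1}+\sum_{j\in E_\beta\setminus J_\beta}w_j\Big),\qquad w_j'=\frac{w_j}{w_{j_0}}\quad(j\in E_\beta\setminus\{j_1\}).$$
The variables with indices outside $I_\beta$ and $J_\beta$ join the torus factor, and the $c_i$ are changed accordingly. The added sum is smaller than $w_{j_1}$. So the substitution respects (1), and its monomial part identifies the sheaves $\mathit{Aff}_P$. We may therefore prove local statements at vertices only.

Near a vertex $b$, the components of $P\setminus\bigcup Z_\beta$ are indexed by $\mathbf j\in\prod E_\beta$; call them *chambers*. The components of $\{u=u(b)\}\setminus\Delta$ are indexed by the $\mathbf i$; call them *sectors*. The sections of $\mathit{Aff}_P$ on the sector $\mathbf i$ form the group $\mathrm{Mon}_{\mathbf i}$ of monomials on $M_{\mathbf i}$, with coefficients in $K^\times$. The transport $\tau_{\mathbf j}:\mathrm{Mon}_{\mathbf i}\to\mathrm{Mon}_{\mathbf i'}$ through the chamber $\mathbf j$ is given by
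$$\mu=\mu'\prod_{i_\beta\neq i'_\beta}f_\beta^{d_\beta},\quad\mu'\in\mathrm{Mon}_{\mathbf i'}\qquad\Longrightarrow\qquad\tau_{\mathbf j}\mu=\mu'\prod_{i_\beta\neq i'_\beta} w_{j_\beta}^{d_\beta}.\tag{2}$$
Here $d_\beta$ is the exponent of $x_{i'_\beta}$ in $\mu$.

Thus only the monomials in $w$ are single-valued around $b$. It follows that $\mathit{Aff}_P$, $\overline{\mathit{Aff}}_P$ and $\Lambda=\mathit{Aff}_P/K^\times$ are direct images from $P\setminus\Delta$. Moreover $\Delta$ is exactly the set where $\Lambda$ has rank less than $n$, so none of its points is $\pi$-smooth.

**Definition.** A *simple fibration* is a map $X\to B$ which, locally on $B$, is isomorphic to a model over an open subset of $P$. An integral affine structure on $B^{sm}\subset B$ has *simple singularities* if $(B,B^{sm})$ is locally isomorphic to pairs $(P,P\setminus\Delta)$ with their integral affine structures.

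A block with $k=l=1$ gives the focus-focus point, and its products with tori give the curved singular loci of [KoSo, §6.4]. The monodromy types are the simple ones of [GS1] whose simplices are unimodular, which is automatic for $n\le3$. The position of $\Delta$ is the one allowed by the functions $c_i$.

We keep the hypothesis of [KoSo] on the $K$-affine structure.

**Fixed Point property.** Every point has a neighbourhood $U$ such that the monodromy on $U\cap B^{sm}$ fixes a point of $(K^\times)^n$. Equivalently, the extension $\mathit{Aff}$ splits there.

### 2.3 Local rigidity

For a vertex $b$, let $L_b$ be the lattice of vector fields generated by the $w_j\partial_{w_j}$ of the torus factor and by the $x_i\partial_{x_i}-x_{i'}\partial_{x_{i'}}$ with $i,i'$ in one block. Put $\mathcal L=\mathcal Hom(\Lambda,\mathbb Z)$.

**Lemma 1.** *For every abelian group $C$ one has $\mathcal Hom(\Lambda,C)=\mathcal L\otimes C$ and $\mathcal Ext^q(\Lambda,C)=0$ for $q>0$. At a vertex $\mathcal L_b=L_b$, with the pairing $(v,\mu)\mapsto v\mu/\mu$.*

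*Proof.* Write $\mathbb Z_U$ for the extension by zero from an open set $U$. By definition there is an exact sequence
$$0\to\bigoplus_\beta\mathbb Z_{P\setminus Z_\beta}\to\mathbb Z^N\oplus\bigoplus_i\mathbb Z_{P\setminus D_i}\to\Lambda\to0 .$$
Near a vertex, $P\setminus Z_\beta$ has contractible components indexed by $E_\beta$. In conical coordinates $D_i$ is the product of a convex cone with contractible complement and a closed subset of the $u$-space. So $P\setminus D_i$ is acyclic near the vertex, by Mayer–Vietoris. Hence $R\mathcal Hom(\Lambda,C)_b$ is the complex
$$C^N\oplus\bigoplus_iC\to\bigoplus_\beta C^{E_\beta},\qquad(\lambda,\alpha)\mapsto\Big(\sum_{i\in A_\beta}\alpha_i-\lambda_j\Big)_{j\in E_\beta},$$
where $\lambda_j=0$ for the constant term. This map is onto, and its kernel is $L_b\otimes C$. ∎

We will use the following remark several times. Let two extensions of a sheaf $\mathcal B$ by $C$ be identified over a subsheaf $\mathcal B_1$. Their Baer difference descends to an extension of $\mathcal B/\mathcal B_1$ by $C$. Its splittings are the isomorphisms between the two extensions which prolong the identification. For us $\mathcal B_1$ will be the constants.

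**Lemma 2.** *A $K$-affine structure with simple singularities and the Fixed Point property is locally isomorphic to some $\mathit{Aff}_P$.*

*Proof.* Near a vertex both $\mathit{Aff}$ and $\mathit{Aff}_P$ split, the latter by Lemma 1. Identify them as extensions. The two maps $\log|\cdot|$ differ by an element of $\mathcal Hom(\Lambda,\mathbb R)_b=L_b\otimes\mathbb R$. Translating the chart and the functions $c_i$ by this vector removes the difference. ∎

**Lemma 3.** *Every isomorphism of germs $\psi:(P,b,\overline{\mathit{Aff}}_P)\to(P',b',\overline{\mathit{Aff}}_{P'})$ is induced by an isomorphism of germs of the models.*

*Proof.* Assume that $b,b'$ are vertices. Since $\mathcal Ext^1(\Lambda,1+K_0)=0$, we can lift $\psi$ to the sheaves $\mathit{Aff}$. It preserves $\Delta$. It also preserves $u$ up to an affine transformation, because $u$ is given by the single-valued sections. As $\bigcup Z_\beta=u^{-1}(u(\Delta))$ near $b$, it matches chambers with chambers and sectors with sectors. So it identifies the groups $\mathrm{Mon}_{\mathbf i}$, and hence the tori $M_{\mathbf i}$, with those of $M'$.

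We claim that these identifications define one birational map. By (2), the multi-indices $\mathbf i,\mathbf i'$ differ in a single block exactly when the subgroup on which all $\tau_{\mathbf j}$ agree has corank one. In this case the exponent $d$ is a surjection onto $\mathbb Z$ with that kernel. Its sign is also intrinsic: when $d(\mu)>0$, the transport $\tau_{\mathbf j}\mu$ is the largest of all transports on the chamber $\mathbf j$. If $d(\mu)\in\{0,1\}$, the rational function $\mu$ is the sum of its distinct transports. Such $\mu$ generate $\mathrm{Mon}_{\mathbf i}$, and the claim follows.

The complement of $\bigcup M_{\mathbf i}$ has codimension two in the smooth affine variety $M$, and likewise for $M'$. We therefore get an isomorphism $M\to M'$. It matches the prime divisors $\{x_i=0\}$, which are the components of $M\setminus\bigcap M_{\mathbf i}$. After renumbering, $x_i'$ is thus $x_i$ times a unit. The units of $M$ are the monomials in $w$.

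The resulting affine formulas for $(\xi',u')$ agree with $\psi$ on the chambers, hence everywhere. Finally, $D_i$ is the closure of the set of points of $P\setminus\Delta$ where $\xi_i$ is not affine, so $\psi(D_i)=D_i'$. By (1) the isomorphism covers $\psi$. ∎

## 3. Functions and automorphisms near a singular point

### 3.1 Norms

Call an exponent $a=(a_i)$ *reduced* if $\min_{i\in A_\beta}a_i=0$ for every $\beta$. Put $d_\beta(a,b)=\min_{i\in I_\beta(b)}a_i$. Let $\mathcal R\subset\mathcal O$ be the sheaf of rational functions with stalks
$$\mathcal R_b=K[M]\big[x_i^{-1}:i\notin\textstyle\bigcup I_\beta(b)\big]=\bigoplus_{a\text{ reduced}}\mathcal R^a_b,\qquad \mathcal R^a_b=x^a\prod_\beta f_\beta^{-d_\beta(a,b)}\,K[w^{\pm1}].$$
By (1), $\mathcal R_b$ is dense in $\mathcal O_b$. If $|\cdot|_u$ is the Gauss norm on $K(w)$, then on $\mathcal R_b$
$$\Big|\sum_a x^a\varphi_a(w)\Big|_b=\max_a e^{\langle a,\xi\rangle}|\varphi_a|_u .\tag{3}$$
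The upper bound follows from (1). It is attained at the Gauss point of any torus $M_{\mathbf i}$ over $b$. Hence the norms are multiplicative and continuous in $b$, and $\mathcal R_b$ has an orthogonal basis of Laurent monomials in $x,w$.

For $\rho\in\{0,\xi_i,h_\beta\}$, let $\mathcal O(\rho)$ be $\mathcal O$ with the norms $|g|_be^{-\rho(b)}$. Let $T$ be the direct image of the tangent sheaf. It is the kernel of
$$\mathcal E=\bigoplus_i\mathcal O(\xi_i)\,\partial_{x_i}\oplus\bigoplus_j\mathcal O\,w_j\partial_{w_j}\longrightarrow\mathcal E'=\bigoplus_\beta\mathcal O(h_\beta),\qquad v\mapsto(vF_\beta).$$
Give these sums the maximum norm. By (3), the induced norm on $T$ is the operator norm on $\mathcal O_b$, so it is intrinsic.

### 3.2 Cohomology of boxes

A *box* around a vertex $b$ is a set
$$V=\{\xi_i\le\xi_i(b)+\eta,\ \ |u_j-u_j(b)|\le\varepsilon\ \text{ for all }i,j\}$$
on which $i\in I_\beta$ implies $\xi_i<\xi_i(b)+\eta$. We take $\varepsilon$ so small relative to $\eta$ that this implication holds at all points of $P$ over the cube $|u_j-u_j(b)|\le\varepsilon$. This is possible because a minimum is at most the mean.

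Boxes form a basis of neighbourhoods of $b$. The preimage of a box is the affinoid domain given by the same inequalities on $\log|x|$ and $\log|w|$. Using strict inequalities, we see that $\pi$ is Stein. Write $\|\cdot\|_V$ for the supremum of the norms over $V$.

**Lemma 4.** *Let $V$ be a box.*

*(a) The sheaves $\mathcal O(\rho)_{r,s}$ and $T_{r,s}$ have no higher cohomology on $V$. Every section of $\mathcal O(\rho)_{r,s}$ over $V$ is represented by some $g\in K[M]$ with $\|g\|_V<e^{-r}$.*

*(b) There are a box $V'\subset V$ and $\gamma>0$ with the following property. If $s-r\le\gamma$, the sections of $\mathcal O_{r,s}$, $\mathcal O(\xi_i)_{r,s}$, $T_{r,s}$ over $V$ restrict on $V'$ to elements of $K_{r,s}$, $K_{r,s}x_i$, $L_b\otimes K_{r,s}$ respectively.*

*Proof.* We start with a remark. Let $\mathcal F$ be a subsheaf of a constant sheaf on a compact space $Y$. Let $\Gamma:Y\times[0,1]\to Y$ contract $Y$ to a point $y_1$, with $\mathcal F_{\Gamma(y,t)}\subset\mathcal F_y$. Then $R\Gamma(Y,\mathcal F)=\mathcal F_{y_1}$. Indeed, the inclusion $\Gamma^*\mathcal F\subset\mathrm{pr}^*\mathcal F$ gives an endomorphism of $H^*(Y,\mathcal F)$. Evaluated at $t=0$ it is the identity, and at $t=1$ it factors through the stalk.

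By density we may replace $\mathcal O$ by $\mathcal R$. By (3) we may treat each $\mathcal R^a(\rho)_r$ separately. Choose $i_\beta\in A_\beta$ with $a_{i_\beta}=0$. If $\rho=\xi_i$ and $a_i=0$, choose $i_\beta=i$ in that block.

Fix $u$. Contract the corresponding slice of $V$ by raising each $\xi_i$, $i\ne i_\beta$, at unit speed until it reaches its upper bound, while $\xi_{i_\beta}$ compensates. Let $y(u)$ be the endpoint. The function $\langle a,\xi\rangle-\rho$ does not decrease in this motion.

The numbers $d_\beta(a,\cdot)$ do not increase. To see this, consider any moment. If $i_\beta\in I_\beta$, then $d_\beta=0$. Otherwise $I_\beta$ contains an index whose coordinate is below its bound, and so has been rising at full speed. In that case every earlier member of $I_\beta$ still belongs to it.

So the stalks decrease, and the remark applies. At $y(u)$ all $d_\beta$ vanish. Thus the derived direct image of $\mathcal R^a(\rho)_r$ on the $u$-cube is the direct sum, over the monomials $x^aw^m$, of the sheaves with stalks
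$$\{c\in K:\ \log|c|+\ell_m(u)<-r\},\qquad\ell_m(u)=\big(\langle a,\xi\rangle+\langle m,u\rangle-\rho\big)(y(u)).$$
The function $\ell_m$ is affine, or affine minus $h_\beta$, hence concave. Contract the cube linearly to a maximum point of $\ell_m$ and apply the remark again. This proves (a) for $\mathcal O(\rho)$. It also shows that the $x^aw^m$ are orthogonal for $\|\cdot\|_V$.

Let $|\cdot|$ denote the $\ell^1$-norm of exponents. Let $|m|_\beta$ be the distance from $m$ to the set of exponents of the $w_j$, $j\in E_\beta$. The maximum of $\ell_m$ is attained at $u=u(b)+\varepsilon\operatorname{sgn}m$. In $\mathcal O(\rho)$ we get
$$\log\frac{\|x^aw^m\|_V}{|x^aw^m|_b}=\begin{cases}\eta|a|+\varepsilon|m|,&\rho=0,\\ \eta(|a|-1)+\varepsilon|m|,&\rho=\xi_i,\ a_i>0,\\ \eta(|a|+|A_\beta|-1)+\varepsilon|m|_\beta,&\rho=\xi_i,\ a_i=0,\ i\in A_\beta,\\ \eta|a|+\varepsilon|m|_\beta,&\rho=h_\beta.\end{cases}\tag{4}$$

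We pass to $T$. For a non-constant term $j\in E_\beta$ put $\theta_j=-w_j\partial_{w_j}$. For the constant term put $\theta_j=x_i\partial_{x_i}+\sum w_{j'}\partial_{w_{j'}}$, with any $i\in A_\beta$ and the sum over the other terms of the block. These sections of $\mathcal E$ have norm $1$ everywhere, and $\theta_jF_\beta=w_j$.

So $g\in\mathcal O(h_\beta)$ has the preimages $gw_j^{-1}\theta_j$. At a given point, the choice $j\in J_\beta$ preserves the norm. Therefore
$$0\to T_{r,s}\to\mathcal E_{r,s}\to\mathcal E'_{r,s}\to0$$
is exact. For $g=x^aw^m$, the choice of $j$ nearest to $m$ preserves $\|\cdot\|_V$, by (4). So the sequence is exact on sections over $V$, and (a) follows for $T$.

For (b), take a box $V'$ with $\eta'<\eta$ and $\varepsilon'<\varepsilon$, and put $\gamma=\min(\eta-\eta',\varepsilon-\varepsilon')$. By (4), restriction to $V'$ multiplies the norm of each monomial by at most $e^{-\gamma}$, except for $1\in\mathcal O$ and $x_i\in\mathcal O(\xi_i)$. This settles the first two cases. A section of $T_{r,s}$ restricts to $\sum\alpha_ix_i\partial_{x_i}+\sum\lambda_jw_j\partial_{w_j}$ with coefficients in $K_{r,s}$. Its image in $\mathcal E'_{r,s}$ is given by the linear map in the proof of Lemma 1, whose kernel is $L_b\otimes K_{r,s}$. ∎

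Part (a) implies completeness: $\mathcal O(\rho)_r=\varprojlim_s\mathcal O(\rho)_{r,s}$.

Part (b) implies a *maximum principle*. If a germ of $\mathcal O$, or of $\mathcal O(\xi_i)$, has norm at most $R$ near a vertex, then it is a constant, or a constant times $x_i$, plus a germ of norm less than $R$.

Consequently
$$\overline{\mathit{Aff}}_P=\mathcal O^\times/(1+\mathcal O_0).$$
Indeed, for a unit $g$ both $\pm\log|g|$ are convex on $P\setminus\Delta$, so $d\log|g|$ is a section of $\Lambda$. After division by a monomial in $w$, the norm of $g$ is constant near the vertex. Then $g\in K^\times(1+\mathcal O_0)$.

### 3.3 Groups of automorphisms

Let $G$ be the sheaf of automorphisms of the model which commute with $\pi$ and act trivially on $\overline{\mathit{Aff}}_P$. Let $G_r$ be the normal subgroup of those $g$ for which $g^*-1$ has norm less than $e^{-r}$ on every stalk of $\mathcal O$.

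**Lemma 5.** *One has $G=\bigcup_{r>0}G_r=\varprojlim G/G_r$. For $0<r<s\le2r$, the map $g\mapsto g^*-1$ induces an isomorphism $G_r/G_s\simeq T_{r,s}$.*

*Proof.* Put $v_g=\sum(g^*x_i-x_i)\partial_{x_i}+\sum(g^*w_j-w_j)\partial_{w_j}\in\mathcal E$. Since $g^*$ is an isometry, $|v_g|\le1$, and $|g^*\mu-\mu|\le|v_g||\mu|$ for every Laurent monomial $\mu$. By (3), $|v_g|$ is the norm of $g^*-1$. On the chambers all coordinates are units, so $|v_g|<1$ there. By the maximum principle $|v_g|<1$ at the vertex as well. Hence $G=\bigcup G_r$.

Conversely, suppose that the coordinates, displaced by a section of $\mathcal E_0$, still satisfy the equations of $M$. By (1) they define an endomorphism over $P$. It is invertible over each box, by the geometric series. With the completeness of $\mathcal E_0$, this gives $G=\varprojlim G/G_r$.

By Taylor's formula, $g\mapsto v_g$ is a homomorphism $G_r\to T_{r,s}$ with kernel $G_s$, and $g^*-1$ agrees with $v_g$ up to norm less than $e^{-s}$. To prove surjectivity, displace the coordinates by $v\in T_r$ near a vertex. The value of $F_\beta$ on the new coordinates lies in $\mathcal O(h_\beta)_{2r}$. Add this value to one non-constant $w_j$ of the block. The equations now hold exactly, and the correction lies in $\mathcal E_{2r}$ near the vertex. ∎

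# Part II

In this part $K$ is arbitrary, and $B$ is a compact connected oriented topological manifold of dimension $n$. A homomorphism $p:1+\mathcal O_0\to1+K_0$ is a *contracting retraction* if it is the identity on constants and maps $1+\mathcal O_r$ into $1+K_r$ for all $r>0$.

**Theorem 1.**

*(a) Let $\pi:X\to B$ be a simple fibration. Then $X$ is smooth and proper, $\pi$ is Stein, and $H^q(X,\mathcal O_X)=H^q(B,K)$. There is a unique $n$-form $\Omega$ with residue $1$. It vanishes nowhere, and $|\Omega/\omega_z|=1$ in toric coordinates. There is a unique contracting retraction $p$ on $B$, and*
$$\mathit{Aff}(X):=\mathcal O^\times/\ker p$$
*is a $K$-affine structure with simple singularities and the Fixed Point property. In residue characteristic zero it is the structure associated with $\Omega$ in [KoSo, §7.2].*

*(b) Let $\mathit{Aff}$ be any $K$-affine structure on $B^{sm}\subset B$ with simple singularities and the Fixed Point property. Then there is a simple fibration $X\to B$, with $\pi$-smooth locus $B^{sm}$, together with an isomorphism $\mathit{Aff}(X)\simeq\mathit{Aff}$. This pair is unique up to a unique isomorphism over $B$.*

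## 4. Approximate gluings

### 4.1 Definitions

Fix the sheaf $\overline{\mathit{Aff}}$ on $B$. In case (a) it is $\mathcal O^\times/(1+\mathcal O_0)$. Consider simple fibrations over open subsets of $B$, equipped with an isomorphism $\mathcal O^\times/(1+\mathcal O_0)\simeq\overline{\mathit{Aff}}$. By Lemmas 2 and 3 they exist locally and are locally isomorphic. So they form a gerbe, with automorphism sheaves $G$.

An *$r$-gluing* consists of such objects on an open cover, together with sections of the sheaves $\mathrm{Isom}/G_r$ on the overlaps which satisfy the cocycle condition.

An $r$-gluing exists for some $r>0$. Indeed, choose objects on a fine finite cover and isomorphisms on the overlaps. After shrinking the cover, all triple products lie in one $G_r$, by Lemma 5 and compactness. For the same reason any two global objects are isomorphic as $r$-gluings for small $r$.

An $r$-gluing determines sheaves $\mathcal O_{t,t'}$ and $T_{t,t'}$ on $B$ for $t'-t\le r$. It also determines
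$$\mathcal M^{(r)}=\mathcal O^\times/(1+\mathcal O_r),\qquad\mathcal N^{(r)}=\mathcal M^{(r)}/K^\times,\qquad\mathcal Q^{(r)}=\ker(\mathcal N^{(r)}\to\Lambda).$$

### 4.2 Vanishing of cohomology

Call a sheaf *acyclic* if all its cohomology on $B$ vanishes, including $H^0$. For an open set $U\subset B$ and an abelian group $C$, Verdier duality reads
$$R\mathrm{Hom}_U(\mathcal F,C)=R\mathrm{Hom}(R\Gamma_c(U,\mathcal F),C)[-n].\tag{5}$$
So $\mathrm{Ext}^*(\mathcal F,C)=0$ for acyclic $\mathcal F$.

**Proposition 1.** *For an $r_0$-gluing, the sheaves $\mathcal O_{r,s}/K_{r,s}$ with $s-r\le r_0$ and the sheaf $\mathcal Q^{(r_0)}$ are acyclic.*

*Proof.* For a sequence of sheaves or groups $\mathcal F^\nu$, consider the reduced product
$$\mathcal F^\infty=\varinjlim_{\nu_0}\prod_{\nu\ge\nu_0}\mathcal F^\nu .$$
Suppose that each point has a basis of neighbourhoods on which no $\mathcal F^\nu$ has higher cohomology. Then a product of flabby resolutions is a flabby resolution of the product. Cohomology of a compact space commutes with filtered colimits. Hence $H^q(B,\mathcal F^\infty)$ is the reduced product of the groups $H^q(B,\mathcal F^\nu)$.

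Take any sequence of pairs $r_\nu<s_\nu$ with $s_\nu-r_\nu\to0$. Put $\mathcal F^\nu=\mathcal O_{r_\nu,s_\nu}$ and $C^\nu=K_{r_\nu,s_\nu}$. The gluing is trivial on small boxes, so the above applies by Lemma 4(a). By Lemma 4(b), $\mathcal F^\infty$ is the constant sheaf $C^\infty$. Therefore $H^*(B,C^\nu)\to H^*(B,\mathcal F^\nu)$ is bijective for large $\nu$.

The sequence was arbitrary. So $\mathcal O_{r,s}/K_{r,s}$ is acyclic whenever $s-r$ is below a fixed bound, and then in general by extensions.

Finally, $\mathcal Q^{(r_0)}$ is the union of the images of $1+\mathcal O_t$ for $t>0$. Each of them has a finite filtration with quotients $\mathcal O_{r,s}/K_{r,s}$. ∎

Thus there is a unique retraction $\operatorname{tr}:\mathcal O_{r,s}\to K_{r,s}$. For $\mathcal N=\mathcal N^{(r_0)}$ we also get, using Lemma 1,
$$\mathrm{Ext}^q(\mathcal N,C)=\mathrm{Ext}^q(\Lambda,C)=H^q(B,\mathcal L\otimes C).\tag{6}$$
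The pairing $T_{r,s}\otimes\mathcal N\to K_{r,s}$, $(v,g)\mapsto\operatorname{tr}(vg/g)$, gives maps
$$\kappa:H^q(B,T_{r,s})\to\mathrm{Ext}^q(\mathcal N,K_{r,s}).$$

**Proposition 2.** *There is $\delta\in(0,r_0]$ such that all the maps $\kappa$ are bijective whenever $s-r\le\delta$.*

*Proof.* Take a sequence as above, and put $T^\nu=T_{r_\nu,s_\nu}$. The functor $C\mapsto\mathrm{Ext}^q(\mathcal N,C)$ commutes with products by (5), and with filtered colimits by (6). So the reduced product of the maps $\kappa$ is the map induced by the pairing $T^\infty\otimes\mathcal N\to C^\infty$.

This pairing factors through $\Lambda$. Indeed, a germ $g$ of $1+\mathcal O_0$ lies in $1+\mathcal O_t$ for some $t>0$. It pairs trivially with $T^\nu$ as soon as $s_\nu-r_\nu\le t$.

By Lemma 4(b) the stalk of $T^\infty$ at a vertex is $L_b\otimes C^\infty$. By Lemma 1 the map $T^\infty\to\mathcal Hom(\Lambda,C^\infty)$ is therefore an isomorphism. By (6) the reduced product of the maps $\kappa$ is bijective. Hence $\kappa$ is bijective for large $\nu$. ∎

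## 5. The $K$-affine structure of a simple fibration

We prove Theorem 1(a). The space $X$ is compact, separated and smooth without boundary, hence proper. The Stein property was checked in §3.2. We regard $X$ as an $r$-gluing for every $r$.

*Cohomology.* By Lemma 4(a) there is an exact sequence
$$0\to\mathcal O_r\to\prod_{\nu\ge1}\mathcal O_{r,r+\nu}\to\prod_{\nu\ge1}\mathcal O_{r,r+\nu}\to0,$$
and there is a similar one for $K_r$. Cohomology commutes with these products, as in §4.2. So Proposition 1 gives $H^q(B,\mathcal O_r)=H^q(B,K_r)$. Let $r\to-\infty$. Since preimages of boxes are affinoid, we obtain $H^q(X,\mathcal O_X)=H^q(B,K)$.

*The retraction.* Since $\mathcal Q^{(r)}$ is acyclic, there is a unique retraction
$$p^{(r)}:(1+\mathcal O_0)/(1+\mathcal O_r)\to(1+K_0)/(1+K_r).$$
For $s>r$, the maps $p^{(s)}$ and $p^{(r)}$ agree modulo $1+K_r$, because their ratio is a homomorphism from $\mathcal Q^{(s)}$ to a constant sheaf. Their limit is the unique contracting retraction. The sheaf $\mathit{Aff}(X)$ is an extension of $\Lambda$ by $K^\times$. It splits locally by Lemma 1.

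*The volume form.* In a model, take positively oriented coordinates $z$ of a torus $M_{\mathbf i}$. The form $\omega_z$ is a Poincaré residue and extends to a nowhere vanishing form on $M$. The ratio of two such local forms is a unit. It lies in $1+\mathcal O_0$ on a dense open set, hence everywhere, since $\overline{\mathit{Aff}}$ is a direct image of a local system. So these forms generate a $(1+\mathcal O_0)$-torsor $\mathcal V$ on $B$.

The singular set does not disconnect $B$ locally, so $\operatorname{Res}$ is defined on all of $B$. The sections of $\mathcal V/(1+\mathcal O_r)$ with residue $1$ correspond to the sections of $\mathcal V/(1+K_0)(1+\mathcal O_r)$. The latter sheaf is a $\mathcal Q^{(r)}$-torsor, so it has exactly one global section. In the limit these sections give $\Omega$. It is unique because $H^0(X,\mathcal O_X)=K$.

*Comparison.* In residue characteristic zero, the structure of [KoSo] is the quotient of $\mathcal O^\times$ by the kernel of the map $g\mapsto\exp\operatorname{Res}(\Omega\log g)$ on $1+\mathcal O_0$. This map is a contracting retraction on $B$, so it equals $p$. ∎

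## 6. Existence and uniqueness

Let $\mathit{Aff}$ be as in Theorem 1(b), and put $\mathit{Aff}^{(r)}=\mathit{Aff}/(1+K_r)$. A *marking* of an $r$-gluing is a homomorphism $\Phi:\mathcal M^{(r)}\to\mathit{Aff}^{(r)}$ which is the identity on constants and on the quotient $\overline{\mathit{Aff}}$.

### 6.1 The first approximation

The retraction $p^{(r)}$ is defined for any $r$-gluing, and by uniqueness every marking restricts to it. So markings are isomorphisms $\mathcal M^{(r)}/\ker p^{(r)}\to\mathit{Aff}^{(r)}$ over $\overline{\mathit{Aff}}$. By Lemma 1 they are the global sections of a torsor under
$$\mathcal L\otimes(1+K_0)/(1+K_r).$$
The colimit of these sheaves as $r\downarrow0$ is zero. By compactness, a marking exists after decreasing $r$, and any two markings agree after decreasing $r$ further.

### 6.2 The inductive step

Fix a marked $r_0$-gluing, and take $\delta$ from Proposition 2.

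**Proposition 3.** *Let $r\ge r_0$ and $s=r+\delta$. A marked $r$-gluing which reduces to the fixed one lifts to a marked $s$-gluing. The lift is unique up to a unique isomorphism of lifts.*

*Proof.* By Lemma 5, the local lifts of the unmarked gluing form a gerbe with band $T_{r,s}$. Put $C=K_{r,s}$.

For a local lift $Y$, the sheaf $\mathcal M^{(s)}$ is an extension of $\mathcal M^{(r)}$ by $(1+\mathcal O_r)/(1+\mathcal O_s)=\mathcal O_{r,s}$. Push it out along $\operatorname{tr}$. On the other hand, pull $\mathit{Aff}^{(s)}$ back along $\Phi$. We get two extensions of $\mathcal M^{(r)}$ by $C$, identified over the constants. Their difference is an extension $E(Y)$ of $\mathcal N^{(r)}$ by $C$.

The splittings of $E(Y)$ are the markings of $Y$ which lift $\Phi$ and equal $\operatorname{tr}$ on $\mathcal O_{r,s}$. For a global lift the last condition is automatic, by the uniqueness of $\operatorname{tr}$.

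An automorphism $v\in T_{r,s}$ of $Y$ sends a unit $g$ to $g(1+vg/g)$. So it acts on $E(Y)$ through the pairing of §4.2, up to a sign which we ignore. By (6) we may identify the Ext groups of $\mathcal N^{(r)}$ and $\mathcal N^{(r_0)}$.

We claim that $\kappa$ kills the class of the gerbe. Take an injective resolution $\mathcal J^\bullet$ of $C$, and put $\mathcal H^\bullet=\mathcal Hom(\mathcal N^{(r)},\mathcal J^\bullet)$. Choose local lifts $Y_\alpha$ and isomorphisms between them on the overlaps. The extensions $E(Y_\alpha)$ are represented by closed sections $\phi_\alpha$ of $\mathcal H^1$. The isomorphisms are represented by sections $\psi_{\alpha\alpha'}$ of $\mathcal H^0$, with $d\psi_{\alpha\alpha'}=\phi_{\alpha'}-\phi_\alpha$. The Čech coboundary of $\psi$ is the image of the obstruction cocycle. So this image is exact in the total Čech complex, as claimed.

By Proposition 2 in degree $2$, a global lift exists. Global lifts are then classified by $H^1(B,T_{r,s})$ and have automorphism group $H^0(B,T_{r,s})$. Twisting by a class $t$ changes the class of $E(Y)$ by $\kappa(t)$. By Proposition 2 in degrees $1$ and $0$, the functor $E$ is an equivalence from global lifts to extensions of $\mathcal N^{(r)}$ by $C$. Hence a lift together with a splitting exists and is unique up to a unique isomorphism. ∎

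### 6.3 Convergence

*Proof of Theorem 1(b).* By §6.1 and Proposition 3 there is a tower of marked $r$-gluings, for $r=r_0+\nu\delta$, $\nu\ge0$.

Cover $B$ by the interiors of boxes $V_\alpha$, near each of which the $r_0$-gluing is identified with a model $X_\alpha$. The lifts of such an identification from one level to the next form a $T_{r,s}$-torsor. It is trivial on $V_\alpha$ by Lemma 4(a). So over $V_\alpha$ the whole tower is identified with that of $X_\alpha$.

On the overlaps we get compatible isomorphisms modulo every $G_r$. By Lemma 5 they converge to isomorphisms satisfying the cocycle condition. These glue the $X_\alpha$ to a simple fibration $X\to B$.

The markings converge to a homomorphism $\mathcal O^\times\to\mathit{Aff}$. Its restriction to $1+\mathcal O_0$ is a contracting retraction, hence equals $p$. So it induces an isomorphism $\mathit{Aff}(X)\simeq\mathit{Aff}$.

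Now take two solutions. By §§4.1 and 6.1 they are isomorphic as marked $r_0$-gluings for some $r_0>0$. Proposition 3 lifts this isomorphism to all levels, and Lemma 5 gives its limit. Finally, an automorphism of a solution lies in some $G_{r_0}(B)$. By Proposition 3 it is trivial at every level. ∎

**Remark.** The fibrations constructed in [KoSo] are simple. So Theorem 1 also implies their independence of the choice of lines, which is Conjecture 11 there.

# Part III

In this part $K$ has residue characteristic zero. Let $B$ be a compact oriented surface and $S\subset B$ a finite set. Let $B\setminus S$ carry an arbitrary $K$-affine structure.

A *solution* over an open set $U$ is a proper Stein map $X\to U$ with a meromorphic $2$-form $\Omega$, subject to the conditions of [KoSo, §7.3]. Namely, over $U\setminus S$ all points are $\pi$-smooth, $\Omega/\omega_z$ is a unit of locally constant norm, and the induced $K$-affine structure is identified with the given one. We normalize $\operatorname{Res}\Omega=1$.

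**Theorem 2.** *Suppose that a solution $X_b$ is given near each $b\in S$. Then there is a solution over $B$ which is isomorphic to $X_b$ near each $b$.*

For example, $xy=1+w^k$, with the map of §2.2 for $h=\max(0,ku)$, is a local solution at a $k$-fold focus-focus point with the Fixed Point property. So the theorem applies to the sphere with six singular points of [KoSo, §4.2.5].

## 7. Surfaces with arbitrary singular points

### 7.1 Convex neighbourhoods

**Lemma 6.** *Each $b\in S$ has an arbitrarily small compact neighbourhood $W_b$ with the following properties. Near every boundary point it is a half-plane or an angle less than $\pi$, with rational sides. Every boundary circle has a corner.*

*Proof.* Let $U\ni b$ be small and open, with Stein preimage in $X_b$. For $y\in U\setminus\{b\}$, the norm $|f|_y$ is the value of $|f|$ at the Gauss point over $y$. Where it is finite, $\log|f|_y$ is locally convex and piecewise affine, with integral slopes.

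Take a compact neighbourhood $W'\subset U$ of $b$. The holomorphic hull of its preimage is compact, so it projects into the interior of a compact set $W''\subset U$. Separate the Gauss points over $\partial W''$ from this hull by functions, then take powers and rescale. By compactness we get finitely many $f_i$ such that
$$\psi=\max\big(0,\max_i\log|f_i|\big)$$
vanishes on $W'$ and exceeds $1$ on $\partial W''$. For generic $t\in(0,1)$, the set $W_b=W''\cap\{\psi\le t\}$ has the required local form.

A boundary circle without corners would be a closed geodesic. Every $\log|f|$ would be convex on it, hence constant. This is impossible, since functions separate the points of a Stein space. ∎

Choose the $W_b$ disjoint, and let $W$ be their union. Let $X^{can}$ be the solution over $B\setminus S$ glued from tori by the monomial transition maps of the $K$-affine structure. Let $\mathcal O^{can}$ be its sheaf of functions.

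**Lemma 7.** *For all $r<s$ one has $H^2_c(B\setminus W,\ \mathcal O^{can}_{r,s}/K_{r,s})=0$.*

*Proof.* We claim that there is $\delta>0$ with the following property. Given $y\in B\setminus W$ and a non-zero integral covector $m$ at $y$, there is a path from $y$ in $B\setminus W$ along which a primitive of the transported covector never increases and drops by $\delta$.

Away from $\partial W$ a short straight segment will do. A point $y$ near $\partial W$ lies on an exterior parallel to a side of $W$. By convexity this parallel can be followed for a fixed distance beyond both ends of the side without meeting $W$. If $m$ is not conormal to the side, follow the parallel in the descending direction. The rate of descent is at least $1$ per unit of lattice length. If $m$ is conormal, follow the parallel until it has just passed a corner, which exists by Lemma 6. Then descend along the exterior parallel to the next side. Compactness gives a uniform $\delta$.

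By (5), it suffices to show that every homomorphism $\lambda$ from our sheaf to a constant sheaf on $B\setminus W$ is zero. The stalks are generated by non-constant monomials of norm less than $e^{-r}$. Transport such a monomial along a succession of the above paths. It remains in $\mathcal O^{can}_r$ and eventually enters $\mathcal O^{can}_s$. The value of $\lambda$ on it is constant along the way, hence zero. ∎

These paths play the role of the lines of [KoSo, §9].

### 7.2 Symplectomorphisms

**Lemma 8.** *Any two solutions over $B\setminus S$ are locally isomorphic. Their automorphisms form the sheaf $\mathrm{Ham}$ of maps $\exp\{f,\cdot\}$, $f\in\mathcal O_0/K_0$. The filtration $\mathrm{Ham}_r=\mathrm{Ham}\cap G_r$ is exhaustive and complete, and $\mathrm{Ham}_r/\mathrm{Ham}_s=\mathcal O_{r,s}/K_{r,s}$ for $0<r<s\le2r$.*

*Proof.* On a box write $\Omega=(1+\phi)\omega_z$, where $\|\phi\|<1$ and $\phi$ has no constant term. Non-zero integers have norm $1$. So $\phi$ is the divergence of a vector field $v$ with $\|v\|\le\|\phi\|$. Pulling back by $\exp(-v)$ replaces $\phi$ by a function of norm at most $\|\phi\|^2$, again without constant term. Iterating, we get coordinates in which $\Omega=\omega_z$. After a monomial substitution they represent any prescribed oriented chart of the $K$-affine structure. This proves the first assertion.

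An automorphism $g$ lies in $G$, so $g^*=\exp v$ with $v\in T_0$. It preserves $\Omega$ exactly when $v$ has no divergence. In that case $\operatorname{Res}((vf)\Omega)=0$ for all $f$. Since
$$\log(g^*z_i/z_i)=\sum_{k\ge1}\frac{v^{k-1}(vz_i/z_i)}{k!},$$
the map $g$ acts trivially on $\mathit{Aff}$ exactly when the functions $vz_i/z_i$ have no constant term. Together these conditions say that $v=\{f,\cdot\}$, where $f$ has no constant term. Then $|v|=|f|$, and the rest follows from Lemma 5. ∎

### 7.3 Gluing

*Proof of Theorem 2.* Define $r$-gluings of solutions over $B\setminus S$ as in §4.1, using $\mathrm{Ham}_r$.

By Lemma 8 and compactness, $X^{can}$ and $X_b$ are isomorphic modulo $\mathrm{Ham}_{r_0}$ near $\partial W_b$, for some $r_0>0$. This gives an $r_0$-gluing which is identified with $X_b$ near $W_b\setminus\{b\}$, and with $X^{can}$ over $B\setminus W$.

Suppose that it has been lifted to level $r$, together with its identifications with the $X_b$. Put $s=r+r_0$. The lifts of these data to level $s$ form a gerbe on $B$. Its band is the extension by zero of $\mathcal O^{can}_{r,s}/K_{r,s}$ from $B\setminus W$. By Lemma 7 it has a global object.

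We obtain an infinite tower. The sheaves $\mathcal O_{r,s}/K_{r,s}$ have no $H^1$ on boxes, by Lemma 4(a). So the tower converges, as in §6.3, to a solution over $B\setminus S$. Over the interior of $W_b\setminus\{b\}$ the limit is identified with $X_b$. Gluing in the $X_b$ gives the required solution over $B$. ∎

## 8. Further generalizations

A common generalization of the two existence theorems would say that in every dimension local solvability implies global solvability. We have neither proved nor disproved this.

There is a heuristic reason to doubt it in dimension three. Let two focus-focus edges merge along a segment and then separate. Along the segment one expects an equation $xy=(1+aw)(1+a'w)$. The $K$-affine structure there records only $aa'$, while the branches at each end prescribe the reductions of both $a$ and $a'$. The two prescriptions need not agree. A proof would require a classification of all local solutions.

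Theorem 1 does not cover the non-unimodular or non-simple singularities allowed in [GS3], and its uniqueness statement concerns simple fibrations only. We have proved Theorem 2 only in residue characteristic zero.
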